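\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
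\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[A universal Cayley correspondence]{A universal Cayley correspondence and quasisymmetric positive representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C07, 53C43, 22E40, 30F60}

\begin{abstract}
We extend the Cayley correspondence of a magical $\fsl_2$-triple from closed surfaces to all hyperbolic Riemann surfaces. Its domain consists of bounded twisted harmonic bundles for the Cayley group together with bounded holomorphic differentials. We construct a canonical injection of this domain onto an open and closed set of bounded harmonic bundles for the canonical real form. We then prove that this set consists exactly of the harmonic extensions of equivariant quasisymmetric $\Theta$-positive circles. On the disc this parameterizes a universal higher rank Teichm\"uller space for each of the four families of positive structures. The holomorphic data alone determine the point if and only if the triple is principal or the surface has no Green's function.
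\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we remove the compactness hypothesis from the Cayley correspondence of Bradlow, Collier, Garc\'ia-Prada, Gothen and Oliveira \cite{BCGGO}, and we characterize its image by positivity. The results hold for every magical $\fsl_2$-triple and every hyperbolic Riemann surface, including the disc and surfaces of infinite type.

Let $G$ be a complex simple Lie group and $\{f,h,e\}\subset\fg$ a magical $\fsl_2$-triple, with canonical real form $G^\R$ and Cayley group $\tilde G^\R\times(\R^+)^{r(e)}$. For a closed Riemann surface of genus at least two with canonical bundle $K$, Theorem B of \cite{BCGGO} provides an injective, open and closed map of moduli spaces of Higgs bundles
\begin{equation}\label{eq:closed}
\cM_{K^{m_c+1}}(\tilde G^\R)\times\bigoplus_{j=1}^{r(e)}H^0(K^{l_j+1})\longrightarrow\cM(G^\R).
\end{equation}
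The integers $m_c$ and $l_j$ are determined by the triple. The image corresponds to a union $\cP_e(G^\R)$ of components of the character variety. The representations in it are $\Theta$-positive in the sense of Guichard--Wienhard \cite{GW}; see \cite{GLW,BGLPW}. The construction of \eqref{eq:closed} uses degrees of reductions, finite-dimensional deformation theory and properness of the Hitchin map. All three depend on compactness.

For $\mathrm{PSL}_2\R$ the correspondence itself does not. By theorems of Wan \cite{Wan} and Markovi\'c \cite{Mar}, bounded quadratic differentials on the disc parameterize the universal Teichm\"uller space of quasisymmetric circle homeomorphisms. We prove a common generalization of this statement and of \eqref{eq:closed}.

To state it, let $X=\Gamma\backslash\HH$, where $\Gamma$ is any torsion-free Fuchsian group, possibly trivial. Write $H^0_b(K^j)$ for the holomorphic differentials that are bounded in the hyperbolic metric. A \emph{bounded $K^j$-twisted harmonic bundle} is a $K^j$-twisted Higgs bundle together with a solution of the Hitchin equation for which the Higgs field is bounded. Denote the set of their isometry classes by $\cN_{K^j}(\,\cdot\,)$, and put
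\[
\cN_e(X)=\cN_{K^{m_c+1}}(\tilde G^\R)\times\bigoplus_{j=1}^{r(e)}H_b^0(K^{l_j+1}).
\]
For closed $X$ this is the domain of \eqref{eq:closed}, by the Hitchin--Kobayashi correspondence.

Let $\cF$ be the flag variety of the positive structure associated to the triple. The velocity of a positive circle $\xi:\partial\HH\to\cF$ is a measure with values in a symmetric cone. We call $\xi$ \emph{quasisymmetric} if this measure is doubling (Definition \ref{def:qs}). For $\mathrm{PSL}_2\R$ this is the Beurling--Ahlfors condition.

\begin{theoremA}[Theorem \ref{thm:positive}]
For every magical $\fsl_2$-triple and every hyperbolic Riemann surface $X=\Gamma\backslash\HH$, there is a canonical bijection between $\cN_e(X)$ and the set of $G^\R$-conjugacy classes of pairs $(\rho,\xi)$, where $\rho:\Gamma\to G^\R$ is a representation and $\xi:\partial\HH\to\cF$ is a $\rho$-equivariant quasisymmetric positive circle. Bounded subsets of $\cN_e(X)$ correspond to uniformly quasisymmetric families, and all these representations are discrete and faithful.
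\end{theoremA}

The bijection factors through $\cN(G^\R)=\cN_K(G^\R)$. A point of this space is a conjugacy class of pairs $(\rho,u)$, where $u$ is a $\rho$-equivariant Lipschitz harmonic map from $\HH$ to the symmetric space of $G^\R$. We give it the uniform topology of \S\ref{sec:metrics}. The holomorphic construction of \cite{BCGGO} turns a point of $\cN_e(X)$ into a $G^\R$-Higgs bundle with a model metric, which in general is not harmonic.

\begin{theoremB}[Theorem \ref{thm:cayley}]
Solve the Hitchin equation on an exhaustion of $\HH$ by discs, with the model metric as boundary value. The solutions converge to a $\Gamma$-invariant harmonic metric, independent of the exhaustion. The resulting map
\[
\Psi_e:\cN_e(X)\longrightarrow\cN(G^\R)
\]
is injective, and its image is open and closed. Every harmonic map in the image has energy density at least that of the Fuchsian one, at every point.
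\end{theoremB}

One might expect to be able to forget the metrics, as on a closed surface, and keep only holomorphic data up to bounded isomorphism. We determine exactly when this is possible.

\begin{theoremC}[Theorem \ref{thm:holomorphic}]
The points of $\cN_e(X)$ are determined by their holomorphic data up to bounded isomorphism if and only if the triple is principal or $X$ has no Green's function. In these cases $\Psi_e$ restricts to a homeomorphism from each bounded set to its image, for smooth convergence on compact sets.
\end{theoremC}

\begin{remark}
For closed $X$, the map $\Psi_e$ is \eqref{eq:closed}, and Theorem A says that $\cP_e(G^\R)$ is the set of all $\Theta$-positive representations. This is the first conjecture in the introduction of \cite{BCGGO}. We use the Lie theory of that paper, but neither its results on moduli spaces nor the closedness theorems of \cite{GLW,BGLPW}.
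\end{remark}

Earlier work on open surfaces concerns split groups and groups of rank two. On the side of Higgs bundles, Benoist--Hulin \cite{BHcubic} related bounded cubic differentials to Gromov hyperbolic convex sets. Li--Mochizuki \cite{LM} constructed harmonic metrics on the $\mathrm{SL}_n\R$-Hitchin section over any hyperbolic surface, and extended to it the energy bound of Li \cite{Li}. Under additional assumptions they also treated families for $\mathrm{SO}_{n,n+1}$ and $\mathrm{Sp}_4\R$. On the side of boundary values, Labourie--Toulisse \cite{LT} studied quasicircles and maximal surfaces for $\mathrm{SO}_{2,n}$. Riestenberg--Smillie \cite{RS} proved that quasisymmetric positive circles for $\mathrm{PGL}_n\R$ have unique harmonic extensions. They raised the problem of identifying these with the maps of Li--Mochizuki, and suggested an extension to $\Theta$-positivity.

Our main concern is the three non-principal families. There the centralizer of the triple has positive dimension, the Hitchin equation is not coercive in its directions, and harmonic metrics at bounded distance from each other need not be isomorphic. The key to Theorem B is that a truncated polyhedral distance is subharmonic between solutions of two \emph{different} equations, the Hitchin equation and the twisted one (Proposition \ref{prop:subharmonic}). This gives both existence and a canonical matching of solutions. The key to Theorem A is a bound for the quasisymmetry constant in terms of the Lipschitz constant (Proposition \ref{prop:apriori}).

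Several ingredients are adapted from the works above. Lemma \ref{lem:slice}(1) is the pointwise form of \cite[\S7.3]{BCGGO}, and Lemma \ref{lem:rigid} follows \cite[\S5.3]{BCGGO}. The domination argument in Proposition \ref{prop:tame} is modeled on \cite{Li,LM}. Applying a quadrilateral inequality where two maps are farthest apart is the method of \cite{RS}, which builds on \cite{BH}. For $\mathrm{PGL}_n\R$, the finiteness in Lemma \ref{lem:transverse} goes back to Saldanha--Shapiro--Shapiro \cite{SSS}.

One question is left open. Outside the cases of Theorem C we make no claim that $\Psi_e$ is continuous. There the matching depends on behavior at infinity, and it would be interesting to find an intrinsic description of the topology it induces on $\cN_e(X)$.

\section{Magical $\fsl_2$-triples and positive structures}

In this section we collect the Lie theory that we need. The letter $A$ denotes positive constants depending only on the triple, and $c$ denotes positive constants that may depend on the other data fixed in a statement. Both may change from line to line. We write $gx$ for the adjoint action.

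\subsection{The Slodowy slice}

Let $\sigma$ be the involution of the magical triple, assumed to integrate to the connected group $G$. Put $H=G^\sigma$ and $H^\R=H\cap G^\R$, and let $\fg=\fh\oplus\fm$ be the eigenspace decomposition. The associated compact form defines an adjoint $x\mapsto x^*$ with $e^*=f$. The Killing form then gives a Hermitian product $\langle\cdot,\cdot\rangle$. Let $C$ be the centralizer of the triple in $H$.

The following facts are from \cite[\S\S2--4]{BCGGO}. There are four cases: $\fg^\R$ is (1) split, with the principal triple, (2) Hermitian of tube type, (3) $\mathfrak{so}_{p,q}$ with $2<p<q$, or (4) quaternionic of type $\mathrm F_4$, $\mathrm E_6$, $\mathrm E_7$ or $\mathrm E_8$. We have $\fc=0$ exactly in Case (1). The $\ad_h$-grading $\fg=\bigoplus\fg_{2j}$ is even, $e,f\in\fm$, and
\[
\ker\ad_f\cap\,\fh=\fc,\qquad \ker\ad_e=\fc\oplus V,\qquad V=\bigoplus_{m>0}V_{2m}\subset\fm,\qquad V_{2m}\subset\fg_{2m}.
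\]
Each $Z_{2m}=\ad_f^mV_{2m}$ lies in $\fh$ or in $\fm$. With $Z=\bigoplus Z_{2m}$, the orthogonal splitting $\fg_0=\fc\oplus Z$ is the eigenspace decomposition of an involution $\theta_e$ of the Lie algebra $\fg_0$. Finally $Z=\C^{r(e)}\oplus\tilde\fm$, where $\C^{r(e)}$ is the center of $\fg_0$ and is fixed by $C$, and $\tilde\fm\subset Z_{2m_c}$. The sum $\fc\oplus\tilde\fm$ is the complexified Cartan decomposition of $\tilde\fg^\R$, which is zero or simple and noncompact.

Put $H_+=\exp(\fh\cap\fg_{>0})$ and $\cZ=H\times_C(f+V)$. For $\phi=\sum\phi_m\in V$, with $\phi_m\in V_{2m}$, define
\begin{equation}\label{eq:Phi}
\psi_m=\ad_f^m\phi_m,\qquad \Phi_0=f+\phi,\qquad \Phi_1=\big(f,(\psi_m)_{m}\big).
\end{equation}
Thus $\Phi_1$ is a tuple of elements of $\fg$.

\begin{lemma}\label{lem:slice}
\begin{enumerate}
\item For $\phi\in V$, the map $\ad_{f+\phi}$ induces an isomorphism $\fh/\fc\to\fm/V$. Hence the natural map $\cZ\to\fm$ is a local biholomorphism.
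\item The map $H_+\times V\to\fm$, $(n,\phi)\mapsto n(f+\phi)$, is injective and proper.
\item For $\phi$ in a bounded set and all $\nu\in\fh$, we have $c^{-1}|[\nu,\Phi_0]|\le|[\nu,\Phi_1]|\le c|[\nu,\Phi_0]|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds for $\phi=0$, since $\fm=V\oplus[f,\fh]$. The general case follows by triangularity, because $\ad_f$ lowers the degree and $\ad_\phi$ raises it. The map in (2) is the restriction to a closed subset of Kostant's isomorphism $\exp(\fg_{>0})\times(f+\ker\ad_e)\to f+\fg_{\ge0}$; see \cite[Lemma 2.1]{GG}. For (3), write $\nu=\nu_\fc+\nu'$ with $\nu'\perp\fc$. Since $[\nu_\fc,f+\phi]\in V$, part (1) shows that both norms are comparable to $|\nu'|+|[\nu_\fc,\phi]|$.
\end{proof}

\subsection{The positive cone}\label{sec:cone}

Let $\{\hat f,\hat h,\hat e\}\subset\fg^\R$ be the Cayley transform of the triple \cite[\S2.4]{BCGGO}. The element $\hat h$ defines opposite parabolic subgroups $P=LU$ and $P^-=LU^-$ of $G^\R$, of type $\Theta$. They fix flags $x_+,x_-\in\cF=G^\R/P$, and $Ux_-$ is the set of flags transverse to $x_+$. Let $\cJ=\bigoplus_{\theta\in\Theta}\fu_\theta$ be the $2$-eigenspace of $\ad_{\hat h}$, decomposed into irreducible $L$-modules, and let $\pi:U\to\cJ$ be the abelianization.

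By \cite[\S8.2]{BCGGO}, the pair $(G^\R,P)$ has a $\Theta$-positive structure. We use the following properties; see \cite{GW}, in particular Theorems 1.3--1.5, and \cite{FK} for Jordan algebras.

\begin{itemize}
\item[(P1)] Each $\fu_\theta$ is a simple Euclidean Jordan algebra, and at most one has dimension greater than one. The unit of $\cJ$ is $\hat e$. The open cone of squares $\Omega=\prod\Omega_\theta$ is the orbit $L^\circ\hat e\cong L^\circ/(L^\circ\cap H^\R)$, and elements of $L$ map $\Omega_\theta$ to $\pm\Omega_\theta$. The spaces $\fu_{\pm\theta}$ generate a subgroup $G_\theta$ of tube type. It contains an element $s_\theta$ acting on the chart $\fu_\theta$ of its Shilov boundary by $\sx\mapsto-\sx^{-1}$.
\item[(P2)] Let $\fa\subset\fl\cap\fm^\R$ be maximal abelian. The decomposition $\hat e=\sum_{\beta\in\Pi}\hat e_\beta$ into $\fa$-weight vectors is a Jordan frame. The set $\Pi$ is a basis of $\fa^*$ permuted by the Weyl group $W_L$ of $(\fl,\fa)$. Every weight of $\cJ$ has the form $(\beta+\beta')/2$ with $\beta,\beta'\in\Pi$.
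\item[(P3)] The semigroup $U^{\ge0}$ generated by the sets $\exp\overline\Omega_\theta$ is closed, and each of its elements is a product of a bounded number of generators. Its interior $U^{>0}$ is dense in it and is a connected component of $\{n\in U: nx_-\text{ is transverse to }x_-\}$. Moreover $U^{>0}U^{\ge0}\subset U^{>0}$.
\end{itemize}

Distinct $\beta,\beta'\in\Pi$ satisfy $\langle\beta,\beta'\rangle\le0$. Indeed, they are orthogonal if they occur in the same $\fu_\theta$, and otherwise $\beta-\beta'$ is not a root. For $\nu\in\fa$ we have $\langle\hat h,\nu\rangle=\sum\beta(\nu)|\hat e_\beta|^2$. Define $\omega_\beta\in\fa$ by $\beta'(\omega_\beta)=\delta_{\beta\beta'}|\hat e_\beta|^{-2}$. Since the dual of an obtuse basis is acute,
\begin{equation}\label{eq:omega}
\langle\omega_\beta,\hat h\rangle=1,\qquad \hat h=2\sum|\hat e_\beta|^2\omega_\beta,\qquad\langle\omega_\beta,\omega_{\beta'}\rangle\ge0.
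\end{equation}
A unitary element of $G$ centralizing $\fc$ conjugates $\{\hat f,\hat h,\hat e\}$ to $\{f,h,e\}$. It carries $\fl\cap\fm^\R$ onto the Hermitian elements of $Z$. So (P2) and \eqref{eq:omega} also hold without hats, for any maximal abelian space $\fa$ of Hermitian elements of $Z$.

Let $Y=G^\R/H^\R$, with base point $o$, distance $d$ and Weyl chamber valued distance $\vec d$. We identify $\Omega$ with $L\cdot o\subset Y$, so that $\hat e$ corresponds to $o$. Write $\sa\ge\sfb$ if $\sa-\sfb\in\overline\Omega$. For $\nu\in\fl\cap\fm^\R$, we have $\exp(\nu)o\ge\hat e$ exactly when $\ad_\nu\ge0$ on $\cJ$. In particular the action of $L$ on $L\cdot o$ preserves the order. Every point of $Y$ is uniquely of the form $n\sa$ with $n\in U$ and $\sa\in\Omega$. It can also be written as $g\sa$ with $g\in H^\R$ and $\sa\ge\hat e$.

\begin{lemma}\label{lem:angle}
Let $\cK\subset UP^-$ be compact. For $g\in\cK$, $s,t\ge0$, $\theta\in\Theta$, and points $\sa\ge\ee^s\hat e$ and $\sfb\le\ee^{-t}\hat e$ of $\Omega$,
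\[
\theta\big(\vec d(g\sfb,\sa)\big)\ge s+t-c,\qquad
d(g\sfb,\sa)\ge\big(d(o,\sa)^2+d(o,\sfb)^2+A^{-1}t\,d(o,\sa)\big)^{1/2}-c.
\]
In particular $d(g\sfb,\sa)\ge d(o,\sa)+A^{-1}t-c$.
\end{lemma}

\begin{proof}
Write $g=n\ell n^-$ with bounded factors. The inequalities on $\sa$ and $\sfb$ imply that $d(n^{-1}\sa,\sa)$ and $d(n^-\sfb,\sfb)$ are bounded. Also $\ell\sfb\le c\,\ee^{-t}\hat e$. So, up to bounded errors, we may replace $g\sfb$ and $\sfb$ by $c^{-1}\ell\sfb$, that is, assume $g=1$. The first inequality is then clear.

Write $\sa=\exp(\nu)o$ and $\sfb=\exp(-\nu'-t\hat h/2)o$, with $\ad_\nu,\ad_{\nu'}\ge0$ on $\cJ$, and choose $\fa\ni\nu$. The value of $\beta\in\Pi$ on the projection of $\nu'$ to $\fa$ is $\langle[\nu',\hat e_\beta],\hat e_\beta\rangle/|\hat e_\beta|^2\ge0$. Hence \eqref{eq:omega} gives $\langle\nu,\nu'\rangle\ge0$ and $\langle\nu,\hat h\rangle\ge|\nu|/A$. Nonpositive curvature gives $d(\sfb,\sa)\ge|\nu+\nu'+t\hat h/2|$, which proves the second inequality. The last one follows because $d(o,\sfb)\ge t/A$.
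\end{proof}

\section{Harmonic bundles and the Cayley map}

\subsection{Metrics and their equations}\label{sec:metrics}

In the disc model, give $\HH$ the metric $\lambda^2|dz|^2$ with $\lambda=(1-|z|^2)^{-1}$, and put $\Delta=\lambda^{-2}\partial_z\partial_{\bar z}$. Then
\begin{equation}\label{eq:lambda}
\Delta\log\lambda=1,\qquad\Delta\lambda\ge\lambda,\qquad\Delta\lambda^{-1}=-\lambda^{-2}.
\end{equation}
If $w$ is continuous and bounded, then $w-\eps\log\lambda$ attains its maximum. By the \emph{maximum principle} on $\HH$ we mean evaluating at this maximum and letting $\eps\to0$. For example, a bounded $w\ge0$ with $\Delta w\ge c^{-1}w$ vanishes. So do bounded holomorphic sections of negative powers of $K$.

A metric $\gamma$ on a holomorphic $H$-bundle $\cE$ is a reduction to $H^\R$. Its contracted curvature is $F_\gamma=-\lambda^{-2}\partial_{\bar z}(\gamma^{-1}\partial_z\gamma)$. Any other metric is $\gamma'=\gamma(\ee^a\cdot,\ee^a\cdot)$ for a unique Hermitian section $a$ of $\cE[\fh]$, and $d(\gamma,\gamma')=|a|$ is the pointwise distance. Let $\Phi=(\Phi^l)$ be a tuple of holomorphic sections of bundles $\cE[\fh]\otimes K^j$ or $\cE[\fm]\otimes K^j$. Put
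\[
\mu(\Phi)=\sum_l[\Phi^l,(\Phi^l)^*],\qquad\cD(\gamma)=F_\gamma+\mu(\Phi),
\]
with adjoints taken for $\gamma$ and the hyperbolic metric. We call $\cD(\gamma)$ the \emph{defect} of $\gamma$, and call $\gamma$ a solution if the defect vanishes. We use the following standard facts \cite{Don,Sim}; see also \cite[\S2]{LM} and \cite{AG}.

\begin{itemize}
\item[(A1)] On a compact surface with nonempty boundary, there is a unique solution with prescribed boundary values.
\item[(A2)] We have $\Delta|a|\ge-|\cD(\gamma)|_\gamma-|\cD(\gamma')|_{\gamma'}$ weakly. With $c$ depending on a bound for $|a|$,
\[
\Delta|a|^2\ge c^{-1}\big(|\nabla a|^2+|[a,\Phi]|^2\big)+\langle\cD(\gamma)-\cD(\gamma'),a\rangle.
\]
\item[(A3)] Solutions at locally bounded distance from a fixed smooth metric satisfy interior estimates for all derivatives.
\end{itemize}

The proofs of these facts are unaffected by the number of fields and by their twisting. For (A1), the flow $\gamma^{-1}\dot\gamma=-\cD(\gamma)$ preserves $H$-metrics and exists for all time as in \cite[\S6]{Sim}. It converges as in \cite{Don}, because $|\cD|$ is a subsolution of the heat equation vanishing on the boundary. The same facts hold for $C$-bundles, and when the terms of $\mu$ are multiplied by smooth nonnegative functions.

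We also need the curvature inequality for holomorphic line subbundles. Let $W$ be a representation of $G$, and $v$ a local holomorphic section of $\cE[W]$ with $v(p)\ne0$ and $\nabla^\gamma v(p)=0$. Then, at $p$,
\begin{equation}\label{eq:line}
\Delta\log\frac{|v|^2_{\gamma'}}{|v|^2_\gamma}\ge\frac{\langle F_\gamma v,v\rangle_\gamma}{|v|_\gamma^2}-\frac{\langle F_{\gamma'}v,v\rangle_{\gamma'}}{|v|_{\gamma'}^2}.
\end{equation}

A harmonic $G^\R$-bundle is a triple $(\cE,\varphi,\gamma)$ with $\varphi\in H^0(\cE[\fm]\otimes K)$ and $F_\gamma+[\varphi,\varphi^*]=0$. It is equivalent to an equivariant harmonic map $u:\HH\to Y$ modulo $G^\R$, with $\varphi$ corresponding to $\partial u$. We say that $u$ is \emph{$\eps$-close} to a family of maps if, on each ball of radius $1/\eps$, it is within distance $\eps$ of some member of the family. In the \emph{uniform topology} of $\cN(G^\R)$, a basic neighborhood of $u$ consists of the maps that are $\eps$-close to $G^\R\cdot u$. For closed $X$, sets that are open in this topology are open in the usual one.

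\subsection{The two equations of a Cayley datum}

Let $T=\exp(\C h)$, and let $(\cE_T,f)$ be the uniformizing Higgs bundle of \cite[\S5]{BCGGO}. Thus $\cE_T[\fg_{2j}]=K^j\otimes\fg_{2j}$, and the hyperbolic metric induces a metric on $\cE_T$ with curvature $h$. Since $[f,f^*]=-h$, this metric is harmonic. Changing the signs of $\hat e$ and $\hat f$ if necessary, its harmonic map is, in the half-plane model, the \emph{Fuchsian map}
\[
u_0(x+iy)=\exp(x\hat e)\cdot(y\hat e).
\]

A \emph{Cayley datum} is a holomorphic $C$-bundle $\cE_C$ with a holomorphic section $\phi$ of $\bigoplus_m\cE_C[V_{2m}]\otimes K^{m+1}$. The holomorphic Cayley map of \cite[\S5.2]{BCGGO} sends it to the Higgs bundle
\[
\cE=(\cE_C\times_X\cE_T)[H],\qquad\varphi=f+\phi.
\]
A metric $k$ on $\cE_C$ induces the \emph{model metric} $k_\star$ on $\cE$, with curvature $F_k+h$. The tuples \eqref{eq:Phi} give two equations for a metric on $\cE$:
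\[
(\mathrm E_0)\quad F_\gamma+\mu(\Phi_0)=0,\qquad\qquad(\mathrm E_1)\quad F_\gamma+\mu(\Phi_1)=0.
\]
The first is the Hitchin equation. The defect of $k_\star$ for the second is the $\fc$-valued section
\begin{equation}\label{eq:twisted}
F_k+[\psi,\psi^*],
\end{equation}
where $\psi$ is the $\tilde\fm$-component of $\psi_{m_c}$. The remaining components of the $\psi_m$ are differentials of degrees $l_j+1$. Therefore $\cN_e(X)$ is the set of isometry classes of triples $(\cE_C,\phi,k)$ such that \eqref{eq:twisted} vanishes and $|\phi|_k$ is bounded. A subset is \emph{bounded} if $\sup|\phi|_k$ is bounded on it.

\begin{definition}
A metric $\gamma$ on $\cE$ is \emph{$b$-tame} if every fiber of $\cE_C$ has a metric $k$ with $|\phi|_k\le b$ and $d(\gamma,k_\star)\le b$. It is \emph{tame} if it is $b$-tame for some $b$. We put $\|\phi\|=\sup_X\inf_k|\phi|_k$.
\end{definition}

\subsection{The Cayley map is injective on bounded gauge orbits}

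\begin{lemma}\label{lem:rigid}
Consider two Cayley data on $\HH$, with tame metrics on their Higgs bundles. Every isometric isomorphism of these Higgs bundles is induced by an isomorphism of the Cayley data.
\end{lemma}

\begin{proof}
In frames of the two bundles $\cE_C\times_X\cE_T$, the isomorphism is an $H$-valued function $g$ with $g(f+\phi)=f+\phi'$. It suffices to show that $g$ lies in the parabolic subgroup $P_h\subset G$ with Lie algebra $\fg_{\ge0}$. For then $g=g_0n$ with $g_0h=h$ and $n\in H_+$. The terms of degree $-2$ give $g_0f=f$, so $g_0\in C$, and $n=1$ by Lemma \ref{lem:slice}(2).

Suppose $\fc$ acts trivially on a representation $W$ of $H$. The components of $g|_W$ that lower the $h$-weight are bounded holomorphic sections of negative powers of $K$. So $g$ preserves the weight filtration of $W$. In Case (1) we take $W=\fg$.

In Case (2), $\fh=\fg_0$ and $gh=\pm h$. The minus sign would make the determinant of $g:\fg_2\to\fg_{-2}$ a nonzero bounded section of a negative power of $K$, since $\fc$ acts on $\fg_{\pm2}$ with trace zero.

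In Case (3), we may lift the adjoint image of $g$ to $\mathrm S(\mathrm O_p\C\times\mathrm O_q\C)$ and take $W=\C^p$. This space contains the vector $v$ of highest $h$-weight in $\C^{p+q}$, so $g$ preserves $\C v$. For $j\le p-2$, the vectors $v,\varphi v,\dots,\varphi^jv$ span the sum of the top $j+1$ weight spaces, whatever $\phi$ is. Hence $g$ preserves this isotropic flag, whose stabilizer is $P_h$.

In Case (4) we use \cite[\S4.4]{BCGGO}. We have $\fh=\fsl_2\C\oplus\fh'=\bigoplus_{|j|\le2}\fg_{4j}$, where the first ideal is generated by the lines $\fg_{\pm8}$ and commutes with $\fc$. Taking it for $W$, we see that $g$ preserves $\fg_8=\C v$. The $\fh'$-component of $\ad_\varphi^2v$ is $v'=\ad_f^2v$, because the other terms have degree at least $8$. So $g$ also preserves $\C v'$. The element $v'\in\fg_4$ is a magical nilpotent of $\fh'$ from Case (2). Thus $h=4h_v+2h_{v'}$, where $h_v$ and $h_{v'}$ are the commuting neutral elements of triples through $v$ and $v'$. An element preserving the line of a nilpotent lies in its Jacobson--Morozov parabolic. Hence $g\in P_{h_v}\cap P_{h_{v'}}\subset P_h$.
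\end{proof}

\subsection{A priori estimates}

\begin{proposition}\label{prop:tame}
Let $(\cE_C,\phi)$ be a Cayley datum on $\HH$ with $\|\phi\|<\infty$.
\begin{enumerate}
\item Every tame solution of $(\mathrm E_0)$ or $(\mathrm E_1)$ is $b$-tame, with $b$ depending only on a bound for $\|\phi\|$. For $(\mathrm E_0)$ one may instead let $b$ depend only on a bound for $|\varphi|_\gamma$.
\item A solution of either equation on a compact disc in $\HH$ with $b$-tame boundary values is $b'$-tame, with $b'$ depending only on bounds for $b$ and $\|\phi\|$.
\item The tame solutions of $(\mathrm E_1)$ are the metrics $k_\star$ with $(\cE_C,\phi,k)\in\cN_e(\HH)$.
\item Every tame solution of $(\mathrm E_0)$ satisfies $|\varphi|_\gamma\ge|f|$, where $|f|$ is the norm in $\fg$.
\end{enumerate}
\end{proposition}

\begin{proof}
We treat (1) and (2) together. Each function estimated below is bounded by tameness, and in (2) its boundary values are bounded in terms of $b$.

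\emph{An upper bound.} For either equation, the Bochner formula gives $\Delta|\Phi|^2\ge|\mu(\Phi)|^2-A|\Phi|^2$. We also have
\[
|\Phi|^2\le A|\mu(\Phi)|+A\inf_{g\in G}|g\Phi|^2\le A|\mu(\Phi)|+A(1+\|\phi\|)^2.
\]
If the first inequality failed, homogeneity and compactness would give a unit tuple with $\mu=0$ on which all invariant polynomials of positive degree vanish. This contradicts the Kempf--Ness theorem. The maximum principle now gives $|\Phi|_\gamma\le c$.

\emph{Equation $(\mathrm E_1)$.} The model metrics form a totally geodesic subspace of the space of metrics on each fiber. Let $k_\star$ be the one nearest to $\gamma$, so that $\gamma=k_\star(\ee^a\cdot,\ee^a\cdot)$ with $a\perp\fc$. The defect of $k_\star$ lies in $\fc$, so (A2) gives $\Delta|a|^2\ge c^{-1}|[a,f]|^2\ge c^{-1}|a|^2$. Hence $a=0$ in (1), and $|a|\le b$ in (2). With the upper bound, this proves all claims about $(\mathrm E_1)$.

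\emph{Equation $(\mathrm E_0)$.} Apply the Iwasawa decomposition for $\fh\cap\fg_{\ge0}$, and then nearest point projection in its Levi factor. This writes $\gamma$ uniquely and smoothly as
\[
\gamma=k_\star(\ee^an\,\cdot,\ee^an\,\cdot),\qquad n\in H_+,\quad a\in Z\cap\fh\text{ Hermitian}.
\]
At each point choose a maximal abelian space $\fa\ni a$ of Hermitian elements of $Z$, and put $r=\max_{\beta\in\Pi}\langle a,\omega_\beta\rangle$. This is a well-defined continuous function. Suppose $r-\eps\log\lambda$ has an interior maximum at $p$, and let $\beta$ attain the maximum defining $r(p)$. By \eqref{eq:omega}, $a-rh$ is dual to a combination of the roots $\beta'\ne\beta$ with nonpositive coefficients. So $\beta(a)\ge2r$ at $p$.

The ray through $\omega_\beta$ is rational. Choose $l>0$ and an irreducible representation $W$ of $G$ with extreme weight $l\omega_\beta$, for a $*$-stable Cartan subalgebra containing $\fa$. Since $\ad_{\omega_\beta}\ge0$ on $\fg_{>0}$, the extreme vector lies in the subspace $W'$ killed by $\fg_{>0}$. The $\fa$-weights of the irreducible $\fg_0$-module $W'$ lie in the convex hull of $lW_L\omega_\beta$. Extend the extreme vector at $p$ to a holomorphic section $v$ of $\cE[W']$ with $\nabla^{k_\star}v(p)=0$. Then $|v|_\gamma=|\ee^av|_{k_\star}\le\ee^{lr}|v|_{k_\star}$, with equality at $p$. As $\omega_\beta\perp\fc$, inequality \eqref{eq:line} gives
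\[
2\eps\ge\langle F_k+h,\omega_\beta\rangle+\langle\mu(\varphi'),\omega_\beta\rangle=1+\langle[\omega_\beta,\varphi'],\varphi'\rangle,\qquad\varphi'=\ee^an\varphi.
\]

Decompose $\varphi'$ by degree. The part of degree $-2$ is $\ee^af$ and contributes $-\ee^{-2\beta(a)}$. The parts of positive degree contribute nonnegatively. The part of degree zero is $\ee^ay$ with $y\in[\fg_2,f]=Z$. Applying $\theta_e$ shows that its $\fa$-weight components satisfy $|y_\alpha|=|y_{-\alpha}|$. So this part contributes $\sum_\alpha\alpha(\omega_\beta)\sinh(2\alpha(a))|y_\alpha|^2$. Each term is nonnegative, since otherwise the reflection in $\alpha$, which lies in $W_L$, would increase $\langle a,\omega_\beta\rangle$. Hence $2\eps\ge1-\ee^{-4r(p)}$. It follows that $r\le0$ in (1), and $r\le c$ in (2).

By \eqref{eq:omega} this bounds $\langle h,a\rangle=\sum\beta(a)|e_\beta|^2$ from above. On the other hand,
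\begin{equation}\label{eq:energy}
\sum_\beta\ee^{-2\beta(a)}|e_\beta|^2=|\ee^af|^2\le|\varphi|_\gamma^2
\end{equation}
bounds each $\beta(a)$ from below. So $a$ is bounded, and then so is $|n\varphi|_{k_\star}$. Lemma \ref{lem:slice}(2) bounds $n$ and $|\phi|_k$, which proves (1) and (2). Finally, $r\le0$ implies $\langle h,a\rangle\le0$, and (4) follows from \eqref{eq:energy} and $\ee^{-t}\ge1-t$.
\end{proof}

\section{The universal Cayley correspondence}

In this section we prove Theorems B and C. An \emph{exhaustion} is an increasing sequence of smooth compact discs $\Sigma_j$ whose interiors cover $\HH$.

\begin{theorem}\label{thm:cayley}
Let $(\cE_C,\phi,k)\in\cN_e(X)$, and pull it back to $\HH$. The solutions of $(\mathrm E_0)$ on $\Sigma_j$ with boundary values $k_\star$ converge to a $\Gamma$-invariant solution $\gamma$, independent of the exhaustion. It satisfies $|\varphi|_\gamma\ge|f|$, and $d(\gamma,k_\star)$ is bounded in terms of $\|\phi\|$. The map
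\[
\Psi_e:\cN_e(X)\to\cN(G^\R),\qquad(\cE_C,\phi,k)\mapsto(\cE,f+\phi,\gamma),
\]
is injective, and its image is open and closed.
\end{theorem}

We compare the two equations in \S\ref{sec:distance}, match their solutions in \S\ref{sec:matching}, and finish the proof in \S\ref{sec:open}.

\subsection{A subharmonic distance}\label{sec:distance}

Let $a\in\fg$ be Hermitian. Choose a $*$-stable Cartan subalgebra containing $a$, and simple roots $\alpha_i$ with $\alpha_i(a)\ge0$. Define $h_0$ by $\alpha_i(h_0)=1$ for all $i$. Let $\varpi_i$ be the fundamental coweights, scaled so that $\langle h_0,\varpi_i\rangle=1$. For $\gamma'=\gamma(\ee^a\cdot,\ee^a\cdot)$ put
\[
\delta(\gamma,\gamma')=\max_i\langle a,\varpi_i\rangle,\qquad\delta_R=\max(R,\delta).
\]
The function $\delta$ is positively homogeneous in $a$ and comparable to $d$. It is Lipschitz in each argument with respect to $d$.

\begin{proposition}\label{prop:subharmonic}
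For every $b$ there is $R>0$ with the following property. Let $\gamma,\gamma'$ be $b$-tame metrics for the same Cayley datum on an open set, each of which solves either $(\mathrm E_0)$ or $(\mathrm E_1)$. Then $\delta_R(\gamma,\gamma')$ is subharmonic.
\end{proposition}

\begin{proof}
At each point $p$ we find a smooth function touching $\delta_R$ from below whose Laplacian at $p$ is nonnegative. If $\delta(p)\le R$, take the constant $R$. Otherwise let $\varpi_i$ attain the maximum. As in the proof of Proposition \ref{prop:tame}, obtuseness of the simple roots gives $\alpha_i(a)\ge\delta(p)>R$. Since $a\in\fh$, we may take the Cartan subalgebra and the simple roots to be $\sigma$-stable.

Take a representation with highest weight $l\varpi_i$. Extend its highest vector at $p$ to a holomorphic section $v$ with $\nabla^\gamma v(p)=0$. Then $l^{-1}\log(|v|_{\gamma'}/|v|_\gamma)$ touches $\delta$ from below. Let $\Phi$ and $\Phi'$ be the tuples in the equations solved by $\gamma$ and $\gamma'$, and compute all adjoints and norms with $\gamma$. By \eqref{eq:line}, it suffices to prove that
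\[
S=\langle\mu(\ee^a\Phi')-\mu(\Phi),\varpi_i\rangle\ge0.
\]

Both values of $\mu$ lie in $\fh$, so we may replace $\varpi_i$ by $\nu=(\varpi_i+\sigma\varpi_i)/2\in\fh$. Let subscripts $\pm$ denote the components on which $\ad_\nu$ is positive or negative. The eigenvalues of $\ad_\nu$ belong to a fixed finite set, so
\begin{equation}\label{eq:S}
S\ge A^{-1}\big(|\ee^a\Phi'_+|^2+|\Phi_-|^2\big)-A\big(|\ee^a\Phi'_-|^2+|\Phi_+|^2\big).
\end{equation}
A root $\alpha$ with $\alpha(\nu)>0$ is positive and involves $\alpha_i$ or $\sigma\alpha_i$, so $\alpha(a)\ge R$. By tameness, Lemma \ref{lem:slice}(3) holds for the norms of both $\gamma'$ and $\gamma$. Applying it once for each, we get
\begin{align*}
|\Phi_+|&\le\ee^{-R}|\ee^a\Phi_+|\le c\,\ee^{-R}\big(|\ee^a\Phi'_+|+|\ee^a\Phi'_-|\big),\\
|\ee^a\Phi'_-|&\le\ee^{-R}|\Phi'_-|\le c\,\ee^{-R}\big(|\Phi_+|+|\Phi_-|\big),
\end{align*}
where $c$ depends only on $b$. For large $R$, adding these gives
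\[
|\Phi_+|+|\ee^a\Phi'_-|\le2c\,\ee^{-R}\big(|\ee^a\Phi'_+|+|\Phi_-|\big).
\]
So \eqref{eq:S} is nonnegative once $R$ is large in terms of $b$.
\end{proof}

\subsection{Matching the solutions}\label{sec:matching}

Fix a Cayley datum on $\HH$ with $\|\phi\|<\infty$. Let $\cS_i$ be the set of tame solutions of $(\mathrm E_i)$.

\begin{proposition}\label{prop:matching}
Let $\gamma\in\cS_i$. The solutions of $(\mathrm E_{1-i})$ on $\Sigma_j$ with boundary values $\gamma$ converge to an element of $\cS_{1-i}$. The limit is independent of the exhaustion, and its distance from $\gamma$ is bounded in terms of $\|\phi\|$. The resulting maps $\cS_0\to\cS_1$ and $\cS_1\to\cS_0$ are mutually inverse.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:tame}, all elements of $\cS=\cS_0\cup\cS_1$, and all solutions on the $\Sigma_j$ with boundary values in $\cS$, are tame with one constant. Fix $R$ for this constant as in Proposition \ref{prop:subharmonic}.

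Write $\sH_jw$ for the harmonic function on $\Sigma_j$ with the same boundary values as $w$. If $w$ is bounded and subharmonic, then $\sH_jw$ increases to the least harmonic majorant $\sH w$. For $\gamma,\gamma'\in\cS$ at bounded distance from each other, write $\gamma'\preceq\gamma$ if
\[
\sH\delta_R(\eta,\gamma')\le\sH\delta_R(\eta,\gamma)\quad\text{for all }\eta\in\cS\text{ at bounded distance from }\gamma.
\]
This relation is transitive.

\emph{Step 1. The solutions $\gamma'_j$ in the statement subconverge, and every limit $\gamma'$ satisfies $\gamma'\preceq\gamma$.} Proposition \ref{prop:subharmonic} gives
\[
\delta_R(\eta,\gamma_j')\le\sH_j\delta_R(\eta,\gamma)\le\sH\delta_R(\eta,\gamma).
\]
Taking $\eta=\gamma$ yields $\delta(\gamma,\gamma'_j)\le R$. So (A3) provides limits, which are tame. Passing to the limit for general $\eta$ gives $\gamma'\preceq\gamma$.

\emph{Step 2. If $\gamma'\preceq\gamma$ and both solve the same equation, then $\gamma'=\gamma$.} Put $\gamma_\tau=\gamma(\ee^{\tau a}\cdot,\ee^{\tau a}\cdot)$, with $\gamma_1=\gamma'$. We extend this geodesic backwards to obtain a test metric $\eta$. With $T_\tau=(1-\ee^{-2\tau\ad_a})/\ad_a$, we have
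\[
\cD(\gamma_\tau)=-\lambda^{-2}\nabla_{\bar z}(T_\tau\nabla_za)-\sum_l\big[\Phi^l,T_\tau[a,(\Phi^l)^*]\big].
\]
Commute $T_\tau$ past $\nabla_{\bar z}$ and $\ad_{\Phi^l}$. Since $a$ is bounded, this gives
\[
\cD(\gamma_\tau)=T_\tau\Xi+O\big(|\nabla a|^2+|[a,\Phi]|^2\big),
\]
where $\Xi$ is independent of $\tau$. Now $\cD(\gamma_1)=0$, and $T_1$ has bounded inverse. So $\Xi$ is of the same order as the error term. By (A2), for each $N>0$ there is $c_N$ with $|\cD(\gamma_{-N})|\le c_N\Delta|a|^2$.

Solve the equation on $\Sigma_j$ with boundary values $\gamma_{-N}$. By (A2) and (A3), a subsequence converges to some $\eta\in\cS$ with
\[
d(\eta,\gamma_{-N})\le c_N\big(\sH|a|^2-|a|^2\big).
\]
The image of the right-hand side under $\sH_j$ tends to zero. Hence, with $w=\delta(\gamma,\gamma')$,
\[
\sH\delta_R(\eta,\gamma_\tau)=\lim_j\sH_j\max\big(R,(N+\tau)w\big)\qquad(\tau=0,1).
\]
Since $\max(R,(N+1)w)-\max(R,Nw)\ge w-R/N$, the hypothesis gives $\limsup_j\sH_jw\le R/N$. As $N$ is arbitrary, $\sH_jw\to0$. But $|a|$ is subharmonic, so $|a|\le\sH_j|a|\le A\,\sH_jw$. Thus $a=0$.

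\emph{Step 3.} Let $\gamma\in\cS_i$ and $\gamma'\in\cS_{1-i}$ with $\gamma'\preceq\gamma$. Step 1 gives $\gamma''\in\cS_i$ with $\gamma''\preceq\gamma'$, and Step 2 gives $\gamma''=\gamma$. So also $\gamma\preceq\gamma'$. Any other element of $\cS_{1-i}$ below $\gamma$ is therefore below $\gamma'$, and equals $\gamma'$ by Step 2. Thus $\preceq$ defines a bijection between $\cS_0$ and $\cS_1$, and all the limits in Step 1 coincide.
\end{proof}

\subsection{The image is open and closed}\label{sec:open}

A harmonic map $u:\HH\to Y$ is \emph{of Cayley type} if its harmonic bundle is isomorphic to $(\cE,f+\phi,\gamma)$ for a Cayley datum and a tame metric $\gamma$. Let $\cC_B$ be the set of $B$-Lipschitz maps of Cayley type.

\begin{proposition}\label{prop:open}
The set $\cC_B$ is closed under locally uniform limits. There is $\eps=\eps(B)>0$ such that every harmonic map that is $\eps$-close to $\cC_B$ is of Cayley type.
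\end{proposition}

\begin{proof}
Use the half-plane model. Trivializing $\cE_T$ by $dz$, a presentation of $(\cE,\varphi)$ by a Cayley datum is the same as a holomorphic lift of $\varphi(\partial_z)$ from $\cE[\fm]$ to $\cE[\cZ]$. By Lemma \ref{lem:slice}(1), every continuous lift is holomorphic. Multiplication by $t>0$ on $\fm$ lifts to $\cZ$ as $[g,v]\mapsto[gt^{-h/2},t\,(t^{h/2}v)]$. So we may equally lift the value of $\varphi$ on the unit field $2y\partial_z$. Tameness says that this last lift, read in unitary frames, stays in a compact subset of $\cZ$.

Consequently, $u$ is of Cayley type exactly when $2y\partial_zu$ has a continuous lift $\zeta_u$ through the local diffeomorphism
\begin{equation}\label{eq:etale}
G^\R\times_{H^\R}\cZ\longrightarrow TY\otimes\C
\end{equation}
whose image is relatively compact modulo $G^\R$. This lift is unique by Lemma \ref{lem:rigid}. For $u\in\cC_B$ it stays in a fixed compact set modulo $G^\R$, by Proposition \ref{prop:tame}(1). If $u_j\in\cC_B$ converge locally uniformly, they converge smoothly, so their lifts are equicontinuous and subconverge. This proves closedness. With uniqueness, it also shows that $\zeta_u$ depends continuously on $u\in\cC_B$.

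Now let $u$ be $\eps$-close to $\cC_B$. For each $p$, choose $u_p\in\cC_B$ within $\eps$ of $u$ on the ball of radius $1/\eps$ about $p$. By interior estimates, $u$ and $u_p$ are $C^1$-close on the unit ball about $p$. So there $2y\partial_zu$ has a lift close to $\zeta_{u_p}$. If two such unit balls meet, the corresponding maps $\zeta_{u_p}$ are close on the intersection, by continuity. These estimates are uniform in $p$, because $\cC_B$ is compact modulo $G^\R$ and everything is invariant under the maps $z\mapsto tz+s$. For small $\eps$, local injectivity of \eqref{eq:etale} forces the local lifts to agree. They form the required lift.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cayley}]
Convergence and the two bounds follow from Propositions \ref{prop:matching} and \ref{prop:tame}. The matching is independent of the exhaustion. So it commutes with isomorphisms of Cayley data, including those covering elements of $\Gamma$, and $\gamma$ is $\Gamma$-invariant.

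By Lemma \ref{lem:rigid}, an isometry between two harmonic bundles obtained in this way comes from an isomorphism of Cayley data. This isomorphism preserves the metrics $k$, because the matching is injective. So $\Psi_e$ is injective. The same argument, applied to deck transformations, shows that an equivariant map of Cayley type comes from a triple $(\cE_C,\phi,k)$ on $X$. Hence the image of $\Psi_e$ consists of all $(\rho,u)$ with $u$ of Cayley type.

This set is open by Proposition \ref{prop:open}. It is closed by the same proposition, since the harmonic maps in a small neighborhood of a Lipschitz map are uniformly Lipschitz.
\end{proof}

\subsection{Dependence on the holomorphic data}

Two points of $\cN_e(X)$ are \emph{boundedly isomorphic} if there is an isomorphism of their Cayley data under which their metrics are at bounded distance.

\begin{theorem}\label{thm:holomorphic}
Boundedly isomorphic points of $\cN_e(X)$ are always equal if and only if $\fc=0$ or $X$ has no Green's function. In these cases $\Psi_e$ is a homeomorphism from each bounded set to its image, for smooth convergence on compact sets modulo unitary gauge transformations.
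\end{theorem}

\begin{proof}
If $\fc=0$, then $\cE_C$ has only one metric. If $X$ has no Green's function, then bounded subharmonic functions on $X$ are constant. For two solutions $k$ and $k(\ee^a\cdot,\ee^a\cdot)$ at bounded distance, (A2) then gives $\nabla a=0$ and $[a,\psi]=0$. So $\ee^a$ is an automorphism of the datum identifying the two metrics.

In both cases, suppose a bounded sequence converges to $(\cE_C,\phi,k)$. By Theorem \ref{thm:cayley} and (A3), the harmonic metrics subconverge to one at bounded distance from $k_\star$. This metric is matched with a boundedly isomorphic point, hence with the same point. So $\Psi_e$ is continuous on the sets $\{\sup|\phi|_k\le b\}$. These are compact by Uhlenbeck compactness and elliptic regularity, so the injection $\Psi_e$ embeds them.

Now suppose $\fc\ne0$ and $X$ has a Green's function. In the disc model, $w=\sum_{g\in\Gamma}\lambda^{-1}\circ g$ then converges to a continuous function on $X$. It is bounded, because $1-|z|^2\le-2\log|z|$ and a Green's function is bounded away from its pole. Let $p$ be the Blaschke product with zero set $\Gamma\cdot0\setminus\{0\}$, and put $q=\sum_{g\in\Gamma}g^*(p\,dz^{m_c+1})$. Then $q(0)\ne0$, and \eqref{eq:lambda} gives $|q|\le-\Delta w\le w$.

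Choose $0\neq v\in\tilde\fm$ and $\nu\in\fc$ with $[\nu,v]=v$. On the trivial bundle take $\psi=\tau qv$, where $\tau>0$, and let all the differentials be zero. The flat metric has defect at most $-c\tau^2\Delta w$. Exhausting $X$ and using (A1)--(A3), we obtain a solution $k_\tau$ within distance $c\tau^2w$ of it. These points of $\cN_e(X)$ are boundedly isomorphic to each other, through the constant gauge transformations $\exp(t\nu)$. They are not all equal, since $\sup|\psi|_{k_\tau}$ is positive and tends to zero with $\tau$.
\end{proof}

\section{Positive circles and harmonic maps}

In this section Higgs bundles play no role. We use the half-plane model, with $\partial\HH=\R\cup\{\infty\}$.

\subsection{Monotone curves}

A curve $n$ from an interval to $U$, not necessarily continuous, is \emph{monotone} if $n(s)^{-1}n(t)\in U^{\ge0}$ for $s<t$. Its velocity is recorded by
\[
\mm[s,t]=\pi(n(t))-\pi(n(s))\in\overline\Omega.
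\]
The curve is \emph{strictly monotone} if $\mm[s,t]\in\Omega$ for all $s<t$. It is \emph{normalized} if $n(0)=1$ and $\mm[0,1]=\hat e$. A strictly monotone curve can be normalized using $U$ and $L^\circ$.

By (P3) and acuteness of $\Omega$, elements $n\in U^{\ge0}$ with $\pi(n)$ in a bounded set satisfy $\log n=\pi(n)+O(|\pi(n)|^2)$. This has two consequences. First, a continuous monotone curve is the product integral of $\mm$, so it is determined by $\mm$ and one value. Second, Helly's theorem holds: monotone curves $n_j$ with $n_j(0)=1$ and locally bounded $\mm_j$ subconverge pointwise to a monotone curve $n$. Moreover $n_j(t_j)\to n(t)$ whenever $t_j\to t$ and $t$ is outside the countable set of discontinuities of $\pi\circ n$.

\begin{lemma}\label{lem:transverse}
Let $n$ be strictly monotone. For every flag $\eta\in\cF$, the flag $n(t)x_-$ is transverse to $\eta$ for all but finitely many $t$. Moreover $n(s)^{-1}n(t)\in U^{>0}$ for $s<t$.
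\end{lemma}

\begin{proof}
A \emph{chain of length $N$} is a piecewise smooth path $n:[0,N]\to U$ such that, for one choice of signs, $n^{-1}\dot n\in\prod\pm\overline\Omega_\theta$ and $\pi(n(j))-\pi(n(j-1))\in\prod\pm\Omega_\theta$ for $j=1,\dots,N$. By (P3), any $N+1$ points of a strictly monotone curve are the integer points of a chain. Call $g\in G^\R$ \emph{admissible} if, for each $N$, every sufficiently long chain has a subchain $n$ of length $N$ with $gnx_-=\tilde nx_-$ for a chain $\tilde n$.

Elements of $P$ are admissible, and so are products of admissible elements. The group $P$ and the elements $s_\theta$ generate $G^\R$ as a semigroup. So if each $s_\theta$ is admissible, then so is an element sending $\eta$ to $x_+$, and the first assertion follows.

Let $\sx$ be the $\fu_\theta$-component of $\pi(n)$ along a chain. Its ordered Jordan eigenvalues are monotone, and strictly so from one integer to the next. Hence each of them vanishes within at most two unit intervals, and $\sx$ is invertible on a long subchain. Write $n=n'\exp\sx$, with $n'$ in the unipotent radical of the parabolic of type $\Theta\setminus\{\theta\}$. This radical is normalized by $s_\theta$. On the subchain, (P1) therefore gives
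\[
s_\theta n=\tilde n\,\ell\,n^-,\qquad\tilde n\in U,\quad\ell\in L\cap G_\theta,\quad n^-\in U^-,
\]
and the $\fu_\theta$-component of $\pi(\tilde n)$ is $-\sx^{-1}$. Differentiating modulo the Lie algebra of $P^-$ gives $\tilde n^{-1}\dot{\tilde n}=\ell(n^{-1}\dot n)$. As $\ell$ is continuous, this lies in a fixed product of signed closed cones.

It remains to see that the increment of $\pi(\tilde n)$ over a unit interval lies in the open cone, in each factor $\fu_\alpha$. For $\alpha=\theta$ this follows from $\det(\sx_0^{-1}-\sx_1^{-1})=\det(\sx_1-\sx_0)/(\det\sx_0\det\sx_1)\ne0$. For $\alpha\ne\theta$ it suffices that $\ell$ acts on $\fu_\alpha$ by scalars. This is clear if $\dim\fu_\alpha=1$. Otherwise $\dim\fu_\theta=1$, so $[\fu_\theta,\fu_{-\theta}]$ is central in $\fl$, and $\ell$ lies in the complex torus it generates. Thus $s_\theta$ is admissible.

Finally, given $s<t$, choose $t'\in(s,t)$ with $n(t')x_-$ transverse to $n(s)x_-$. By (P3), $n(s)^{-1}n(t')\in U^{>0}$, and then $n(s)^{-1}n(t)\in U^{>0}$.
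\end{proof}

A triple of flags is \emph{positive} if it is $G^\R$-equivalent to $(x_-,nx_-,x_+)$ with $n\in U^{>0}$. By (P3), positivity is an open and closed condition on pairwise transverse triples. A \emph{positive circle} is a continuous map $\xi:\partial\HH\to\cF$ sending distinct points to transverse flags and sending one, hence every, cyclically ordered triple to a positive triple. After applying an element of $G^\R$, we have $\xi(\infty)=x_+$ and $\xi(t)=n(t)x_-$. Here $n$ is strictly monotone, by (P3) and connectedness of $\{s<t\}$.

\begin{definition}\label{def:qs}
Let $\cQ_M$ be the set of continuous strictly monotone curves $n:\R\to U$ such that $\mm(I)\le M\mm(I')$ for all adjacent intervals $I,I'$ of equal length. A positive circle is \emph{$M$-quasisymmetric} if its curve $n$ lies in $\cQ_M$, and \emph{quasisymmetric} if this holds for some $M$.
\end{definition}

For $n\in\cQ_M$ and intervals $J\subset I$, repeated bisection gives
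\begin{equation}\label{eq:holder}
c^{-1}(|J|/|I|)^{c}\,\mm(I)\le\mm(J)\le c\,(|J|/|I|)^{1/c}\,\mm(I),\qquad c=c(M).
\end{equation}
Hence the normalized elements of $\cQ_M$ form a compact set for locally uniform convergence.

\subsection{Regular maps}

A map $u:\HH\to Y$ is \emph{$B$-regular} if, for all $p,q\in\HH$ and $\theta\in\Theta$,
\[
d(u(p),u(q))\le B(d(p,q)+1),\qquad d(p,q)\le B\big(\theta(\vec d(u(p),u(q)))+1\big).
\]
These are the uniformly regular quasi-isometric embeddings of Kapovich--Leeb--Porti. Their Morse lemma \cite{KLP1} and local-to-global principle \cite{KLP2} give the following.

\begin{itemize}
\item[(R1)] A $B$-regular map has a continuous boundary map $\partial\HH\to\cF$ sending distinct points to transverse flags. The boundary map is unchanged by bounded perturbations of $u$. For fixed $B$, it depends continuously on $u$ for locally uniform convergence.
\item[(R2)] For every $B$ there are $\eps$ and $B'$ such that a map that is $\eps$-close to the family of $B$-regular maps is $B'$-regular.
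\end{itemize}

Let $\cR_B$ be the set of $B$-regular harmonic maps whose boundary map is a positive circle. We call a harmonic map \emph{positive} if it lies in some $\cR_B$. By the interior gradient estimate for harmonic maps, the elements of $\cR_B$ are uniformly Lipschitz.

\begin{lemma}\label{lem:regular}
The set $\cR_B$ is closed under locally uniform limits. There is $\eps=\eps(B)>0$ such that every harmonic map that is $\eps$-close to $\cR_B$ is positive.
\end{lemma}

\begin{proof}
The first claim follows from (R1), since positivity is closed among transverse triples. For the second, let $u_j$ be $1/j$-close to $\cR_B$, with $u_j(i)=o$. These maps are eventually $B'$-regular, and they subconverge to an element of $\cR_B$. By (R1) and openness of positivity, they are eventually positive along the subsequence.
\end{proof}

\subsection{Harmonic extensions}

For $n\in\cQ_M$ define $\bar n:\HH\to Y$ by
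\[
\bar n(x+iy)=n(x)\cdot\mm[x,x+y].
\]
This construction commutes with the action of $L^\circ U$ and with the maps $z\mapsto tz+s$. So at any given point of $\HH$ we may assume that the point is $i$, that $n$ is normalized, and that $\bar n(i)=o$. We write $\mathsf M_{p,r}$ for the mean over the circle of radius $r$ about $p$.

\begin{lemma}\label{lem:coarse}
The map $\bar n$ is $B$-regular with $B=B(M)$. Its boundary map is the positive circle $t\mapsto n(t)x_-$, $\infty\mapsto x_+$. There are $\kappa,r_0>0$, depending only on $M$, such that
\begin{equation}\label{eq:drift}
\mathsf M_{p,r}\,d(\sy,\bar n)\ge d(\sy,\bar n(p))+\kappa r\qquad(p\in\HH,\ \sy\in Y,\ r\ge r_0).
\end{equation}
\end{lemma}

\begin{proof}
The upper bound in the definition of regularity follows from compactness of the normalized curves. The lower bound on vertical lines follows from \eqref{eq:holder}. This also covers pairs $x+iy$, $x'+iy'$ with $|x-x'|\le\max(y,y')$. For any other pair we may take $x=0$, $x'=1$ and $n$ normalized. Let $w_0\in H^\R$ be the Weyl element of $\{\hat f,\hat h,\hat e\}$, which exchanges $x_\pm$ and acts on $\Omega$ by inversion. By Lemma \ref{lem:transverse}, $g=w_0n(1)$ stays in a compact subset of $UP^-$. The lower bound now follows from \eqref{eq:holder} and Lemma \ref{lem:angle}, applied to bounded multiples of $\sa=\mm[0,y]^{-1}$ and $\sfb=\mm[1,1+y']$. The boundary map is read off along vertical lines, and it is positive by Lemma \ref{lem:transverse}.

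For \eqref{eq:drift}, normalize at $p=i$ and write $\sy=g\sa$ with $g\in H^\R$ and $\sa\ge\hat e$. Fix $\eps>0$. The pairs $(n,g)$ form a compact set. So Lemma \ref{lem:transverse} provides a compact $\cK\subset UP^-$ and a constant $c$, depending on $M$ and $\eps$, with the following property. For large $r$, a proportion at least $1-\eps$ of the points $x+iy$ of the circle satisfy $|x|\le c$, $y\le c\,\ee^{-r}$ and $g^{-1}n(x)\in\cK$. At these points, \eqref{eq:holder} and Lemma \ref{lem:angle} give $d(\sy,\bar n)\ge d(\sy,o)+3\kappa r-c$, with $\kappa$ independent of $\eps$. At the other points, $d(\sy,\bar n)\ge d(\sy,o)-B(r+1)$. Take $\eps$ small and then $r$ large.
\end{proof}

We will use Reshetnyak's inequality \cite[Proposition 2.4]{St}, valid for any four points of $Y$:
\begin{equation}\label{eq:quad}
d(\sy_1,\sy_2')^2+d(\sy_1',\sy_2)^2\le d(\sy_1,\sy_1')^2+d(\sy_2,\sy_2')^2+2\,d(\sy_1,\sy_2)\,d(\sy_1',\sy_2').
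\end{equation}
Given \eqref{eq:drift}, existence and uniqueness in the next proposition follow the argument of \cite{RS}. We include it because we need uniform constants.

\begin{proposition}\label{prop:extension}
For $n\in\cQ_M$ there is a unique harmonic map $u_n$ at bounded distance from $\bar n$. The distance is bounded in terms of $M$, and $u_n$ depends continuously on the normalized curve $n\in\cQ_M$. Conversely, every positive harmonic map is $G^\R$-equivalent to some $u_n$.
\end{proposition}

\begin{proof}
By center of mass smoothing \cite[Proposition 3.4]{BH}, there is a smooth map $v$ whose distance from $\bar n$ and whose first two derivatives are bounded in terms of $M$. By \eqref{eq:drift}, fix $r=r(M)$ such that $\mathsf M_{p,r}\,d(\sy,v)\ge d(\sy,v(p))+1$ for all $p$ and $\sy$. Let $u$ be the harmonic map on a large ball with boundary values $v$. Let $D=d(u(p),v(p))$ be the maximum of $d(u,v)$. Since $\Delta d(u,v)\ge-c$, comparison with the Lipschitz function $\log\lambda$ shows that $p$ is at distance at least $D/c$ from the boundary. So we may assume that the ball of radius $r+2$ about $p$ lies in the domain.

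On this ball $w=d(v(p),u)$ satisfies $w\le D+c$, $w(p)=D$ and $\Delta w^2\ge c^{-1}|du|^2$. By Green's formula, the energy on the ball of radius $r+1$ is at most $c(D+1)$. The Bochner and mean value inequalities then give $|du|\le c\sqrt{D+1}$ on the ball of radius $r$. Apply \eqref{eq:quad} to $u(p),u(z)$ and $v(p),v(z)$, and average over the circle of radius $r$. This gives
\[
(D+1)^2+D^2\le2D^2+c\sqrt{D+1},
\]
so $D\le c$. Letting the ball grow proves existence, with the stated bound.

Suppose there are two such harmonic maps, with $\sup d(u,u')>0$. After recentering and passing to a limit in $\cQ_M$, the supremum is attained, so $d(u,u')$ is constant. By the equality case in the convexity of the distance \cite{SY}, the geodesics through $u(z)$ and $u'(z)$ are all parallel. The sum of the Busemann functions of their two common endpoints is then constant along $u$. But letting $\sy\to\infty$ in \eqref{eq:drift} shows that the circular means of each Busemann function along $u$ tend to $+\infty$. This contradiction proves uniqueness. Continuity follows from uniqueness and the uniform bound.

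Conversely, let $u\in\cR_B$ have boundary map given by $n$. Recenter any point of $\HH$ at $i$, and use $L^\circ U$ to move its image to $o$. The maps so obtained lie in a compact subset of $\cR_B$, by Lemma \ref{lem:regular}. By (R1), the corresponding values of $n(0)$, $\mm[-1,0]$ and $\mm[0,1]$ stay in compact subsets of $U$ and $\Omega$. Hence $n$ lies in some $\cQ_M$, and $d(u,\bar n)$ is bounded.
\end{proof}

Thus taking boundary values is a bijection from positive harmonic maps to quasisymmetric positive circles. In particular, quasisymmetry is invariant under all orientation-preserving isometries of $\HH$.

\section{Positive representations of Fuchsian groups}

In this section we identify the image of the Cayley map and prove Theorem A.

\begin{theorem}\label{thm:positive}
A harmonic map $\HH\to Y$ is of Cayley type if and only if it is positive. Consequently $\Psi_e$, followed by taking boundary values, is a bijection from $\cN_e(X)$ to the set of conjugacy classes of pairs $(\rho,\xi)$ with $\xi$ a $\rho$-equivariant quasisymmetric positive circle. The quasisymmetry constant and $\sup|\phi|_k$ are each bounded in terms of the other, and $\rho$ is discrete and faithful.
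\end{theorem}

Both implications are proved by deforming to the Fuchsian map. One of them needs an a priori estimate, which we establish first.

\subsection{Maps of Cayley type have positive drift}

\begin{lemma}\label{lem:stable}
There are $\kappa,D_0>0$, depending only on $B$, such that
\[
\mathsf M_{p,1}\,d(\sy,u)\ge d(\sy,u(p))+\kappa
\]
whenever $u\in\cC_B$ and $d(\sy,u(p))\ge D_0$.
\end{lemma}

\begin{proof}
Otherwise Proposition \ref{prop:open} gives, in the limit, a map $u\in\cC_B$ and a Busemann function whose pullback by $u$ has the mean value property on one unit circle. This pullback is subharmonic and real analytic, so it is harmonic on $\HH$. Let $\nu$ be the gradient of the Busemann function along $u$, a unit section of $\cE[\fm]$. The Hessian of the Busemann function is the nonnegative operator $|\ad_\nu|$. Hence $[\nu,\varphi]=0$, and $\nu$ is parallel, so holomorphic.

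The Killing pairing with $\nu$ vanishes on $[\fh,\varphi]$. Identify $V_{2m}$ with $Z_{2m}$ by $\ad_f^m$, and $Z_{2m}$ with its dual. The restriction of this pairing to $V_{2m}$ is then a holomorphic section $\nu_m$ of $\cE_C[Z_{2m}]\otimes K^{-m}$. It is bounded for the solution $k$ matched with the harmonic metric. Vanishing of the pairing on $[\fc,\phi]$ says that $[\nu_{m_c},\psi]\in\fc$ is orthogonal to $\fc$, hence zero. For $m\ne m_c$, the space $Z_{2m}$ is central in $\fg_0$. So $[\nu_m,\psi]=0$ for all $m$. Since \eqref{eq:twisted} vanishes, the Bochner formula gives
\[
\Delta|\nu_m|_k^2\ge2m|\nu_m|^2_k+|[\psi^*,\nu_m]|_k^2.
\]
Thus every $\nu_m$ vanishes. But $\fm=V+[\fh,\varphi]$ by Lemma \ref{lem:slice}(1). So $\nu=0$, a contradiction.
\end{proof}

\subsection{A bound for the quasisymmetry constant}

\begin{proposition}\label{prop:apriori}
If $u\in\cC_B$ is positive, then its boundary map is $M$-quasisymmetric with $M$ depending only on $B$. Hence $u\in\cR_{B'}$ with $B'$ depending only on $B$.
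\end{proposition}

\begin{proof}
By Proposition \ref{prop:extension} we may assume $u=u_n$. So $d(u,\bar n)$ is bounded, by a constant that we do not yet control. Identify the interval $I=[x,x+y]$ with the point $x+iy$. For $J\subset I$ put $[I:J]=\log(|I|/|J|)$. The corresponding points of $\HH$ are at distance at most $[I:J]+1$.

In this proof $A$ may depend on $B$. The constants $c$ may also depend on two parameters $\eps$ and $Q$, which will be chosen in terms of $B$.

The function $\chi(n'\sa)=\log\det\sa$, for $n'\in U$ and $\sa\in\Omega$, is Lipschitz on $Y$. Put
\[
\chi_n(I)=\chi(\bar n(I))=\log\det\mm(I),\qquad\chi_u(I)=\chi(u(I)).
\]
Call $I$ \emph{good} if $\chi_n(J)\ge\chi_n(I)-Q[I:J]$ for all $J\subset I$. The function $\chi_u$ is $A$-Lipschitz, and $\chi_n-\chi_u$ is bounded. So for $Q\ge2A$, the function $J\mapsto\chi_n(J)+Q[I:J]$ attains its minimum over subintervals of $I$. A minimizer $I^*$ is good, and $\chi_n(I^*)+Q[I:I^*]\le\chi_n(I)$. Let $D$ be the supremum of $d(u(I),\bar n(I))$ over good intervals. Then, for every $I$,
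\begin{equation}\label{eq:depth}
\tfrac12Q\,[I:I^*]\le\chi_n(I)-\chi_u(I)+A(D+1).
\end{equation}

\emph{Step 1. There are a constant $c$ and a compact $\cK\subset UP^-$, depending only on $Q$, with the following property. If $n$ is normalized, $[0,1]$ is good and $g\in H^\R$, then $g^{-1}n(I_1)\subset\cK$ for some interval $I_1\subset[0,1]$ with $|I_1|\ge1/c$.}

Consider any sequence of such pairs $(n_j,g_j)$. By Helly's theorem it subconverges on $[0,1]$ to a pair $(n,g)$. The limit satisfies $\det\mm(J)\ge|J|^Q$, so it is strictly monotone. By Lemma \ref{lem:transverse}, $g^{-1}n(t)\in UP^-$ at some point of continuity $t\in(0,1)$. For large $j$, the curves $g_j^{-1}n_j$ then map a fixed neighborhood of $t$ into a fixed compact subset of $UP^-$. This excludes a sequence of counterexamples.

\emph{Step 2. For suitable $\eps$ and all sufficiently large $Q$, we have $D\le c$.}

We may assume that $D$ is large. Choose a good $I$ with $d(u(I),\bar n(I))\ge D-1$, and normalize so that $I=[0,1]$ and $\bar n(I)=o$. Write $u(I)=g\sa$ with $g\in H^\R$ and $\sa\ge\hat e$, and take $I_1$ from Step 1.

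Let $\omega$ be the harmonic measure of the complement in $\partial\HH$ of the left half of $I_1$. Points with $\omega<1/2$ lie in the half-disc over that left half, so they correspond to subintervals of $I_1$. Start at a point with $\omega<1/4$ within distance $c$ of $I$. Take $N=\lfloor\eps D\rfloor$ independent steps of length one in uniformly random directions. Since $\omega$ is harmonic, the endpoint has $\omega<1/2$ with probability greater than $1/2$. If $\eps\le1/(2B)$, then $d(o,u)\ge D_0$ throughout the walk. By Lemma \ref{lem:stable}, each increment of $d(o,u)$ has conditional mean at least $\kappa$, and it is bounded by $B$. By Chebyshev's inequality, the total increase is at least $\kappa N/2$ with probability greater than $1/2$. So there is $J_0\subset I_1$ with
\[
d(I,J_0)\le\eps D+c,\qquad d(o,u(J_0))\ge(1+\kappa\eps/2)D-c.
\]
Since $\chi_n(J_0)\le\chi_n(I)\le\chi_u(J_0)+AD+c$, inequality \eqref{eq:depth} gives $[J_0:J_0^*]\le AD/Q+c$. So the good interval $J=J_0^*\subset I_1$ satisfies
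\begin{equation}\label{eq:J}
d(u(I),u(J))\le A(\eps+1/Q)D+c,\qquad d(o,u(J))\ge(1+\kappa\eps/2-A/Q)D-c.
\end{equation}

Put $s=d(o,\bar n(J))$, so that $s\le AD+c$. By Step 1, Lemma \ref{lem:angle} applies to $\sa$ and $\sfb=\mm(J)\le\hat e$. It gives
\[
d(u(I),\bar n(J))^2\ge d(u(I),o)^2+s^2-cD.
\]
Insert this in \eqref{eq:quad} for the points $u(I),u(J)$ and $o,\bar n(J)$. Using $s^2-2st\ge-t^2$ with $t=d(u(I),u(J))$, we obtain
\[
D^2\ge d(u(J),\bar n(J))^2\ge d(o,u(J))^2-d(u(I),u(J))^2-cD.
\]
Choose $\eps$ small and then $Q$ large, in terms of $A$ and $\kappa$. By \eqref{eq:J}, the right-hand side is at least $(1+\kappa\eps/2)D^2-cD$. Hence $D\le c$.

\emph{Step 3. We have $|\chi_n-\chi_u|\le c$.}

The lower bound follows from \eqref{eq:depth}. Let $E=\max(0,\sup(\chi_n-\chi_u))$, which is finite. For $n_1,n_2\in U$ and $\sa_1,\sa_2\in\Omega$, we have
\begin{equation}\label{eq:horo}
\pi(n_1^{-1}n_2)\le\ee^{A(t+1)}\sa_1,\qquad t=d(n_1\sa_1,n_2\sa_2).
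\end{equation}
Indeed, we may take $n_1=1$ and $\sa_1=\hat e$. The projection $Y\to\Omega$ is $1$-Lipschitz, so $d(o,n_2o)\le2t$. This bounds $|\pi(n_2)|$ by $\ee^{A(t+1)}$.

Given $I$, let $I_-$ and $I_+$ be the adjacent intervals of the same length on its left and right, and put $J_\pm=I_\pm^*$. By \eqref{eq:depth}, both $J_\pm$ are within distance $2E/Q+c$ of $I$. They are good, so $d(\bar n(J_-),\bar n(J_+))\le AE/Q+c$ by Step 2. The interval between their left endpoints contains $I$. Hence \eqref{eq:horo} gives
\[
\chi_n(I)\le\chi_n(J_-)+AE/Q+c\le\chi_u(I)+AE/Q+c.
\]
So $E\le AE/Q+c$. We fix $Q$ large enough that also $A/Q\le1/2$ here, and obtain $E\le c$.

Finally, let $I,I'$ be adjacent intervals of equal length. Step 3 gives $\det\mm(I\cup I')\le c\det\mm(I)$. Since $\mm(I)\le\mm(I\cup I')$, all eigenvalues of $\mm(I\cup I')$ relative to $\mm(I)$ lie in $[1,c]$. Thus $\mm(I')\le c\,\mm(I)$. The last assertion follows from Lemma \ref{lem:coarse} and Proposition \ref{prop:extension}.
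\end{proof}

\subsection{Maps of Cayley type are positive}\label{sec:forward}

Proposition \ref{prop:apriori} and Lemma \ref{lem:regular} have two consequences. First, a locally uniform limit of positive maps in $\cC_B$ is positive. Second, consider maps in $\cC_B$ given by $(\cE,\varphi,\gamma)$ and $(\cE,\varphi',\gamma')$, where $d(\gamma,\gamma')+|\varphi-\varphi'|_\gamma$ is uniformly small in terms of $B$. By (A3), each map is $\eps$-close to the orbit of the other. So if one is positive, then so is the other. We use these facts in three steps, in the disc model.

\emph{Step 1. If $\gamma,\gamma'\in\cS_0$ are at bounded distance and one of them gives a positive map, then so does the other.} Divide the pointwise geodesic from $\gamma$ to $\gamma'$ into $N$ equal parts. Solve $(\mathrm E_0)$ on $\Sigma_j$ with the $N+1$ resulting boundary values. By (A2) and (A3), we obtain in the limit tame solutions $\gamma=\gamma_0,\dots,\gamma_N=\gamma'$ with consecutive distances at most $\sup d(\gamma,\gamma')/N$. By Proposition \ref{prop:tame}, their maps lie in $\cC_B$ with $B$ independent of $N$. Take $N$ large.

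\emph{Step 2. Suppose a Cayley datum and a metric $k$ extend to a neighborhood of the closed disc. Then every solution of $(\mathrm E_0)$ at bounded distance from $k_\star$ gives a positive map.} We may replace $k$ by a constant metric in a holomorphic trivialization. Then $|\phi|_k\le c\lambda^{-2}$. Since $[\phi,f^*]=0$, the defect of $k_\star$ for the Higgs field $f+\tau\phi$ is $\tau^2[\phi,\phi^*]$. By \eqref{eq:lambda} and (A1)--(A3), for each $\tau\in[0,1]$ there is a solution $\gamma_\tau$ with $d(\gamma_\tau,k_\star)\le c\lambda^{-1}$. Its defect for $f+\tau'\phi$ is at most $c|\tau-\tau'|\lambda^{-2}$. So $d(\gamma_\tau,\gamma_{\tau'})\le c|\tau-\tau'|$, by (A2). The map at $\tau=0$ is Fuchsian, hence positive. Therefore the map at $\tau=1$ is positive, and Step 1 gives the claim.

\emph{Step 3. The general case.} Let $(\cE_C,\phi,k)\in\cN_e(\HH)$. For $r<1$, give the disc $|z|<r$ its own hyperbolic metric, with conformal factor $\lambda_r=r/(r^2-|z|^2)$. In terms of the original norms, its twisted equation is
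\[
F_{k_r}+(\lambda/\lambda_r)^{2m_c}[\psi,\psi^*]=0.
\]
Solve it with boundary values $k$. Since $0\le1-\lambda/\lambda_r\le(1-r^2)\lambda$, the defect of $k$ for this equation is at most $c(1-r^2)\lambda$. By \eqref{eq:lambda} and (A2), the function $d(k,k_r)+c(1-r^2)\lambda$ is subharmonic. Its boundary value is $c$, so $d(k,k_r)\le c$ independently of $r$.

Apply Theorem \ref{thm:cayley} to $(\cE_C,\phi,k_r)$ on the smaller disc. We obtain harmonic metrics at uniformly bounded distance from the corresponding model metrics. Their harmonic maps $u_r$ are positive by Step 2, and the maps $z\mapsto u_r(rz)$ lie in a fixed $\cC_B$. As $r\to1$, the metrics subconverge to a solution of $(\mathrm E_0)$ on $\HH$ at bounded distance from $k_\star$. Its harmonic map is a limit of positive maps in $\cC_B$, so it is positive. By Step 1, $\Psi_e(\cE_C,\phi,k)$ is positive.

\subsection{Positive maps are of Cayley type}\label{sec:backward}

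Let $n\in\cQ_M$. We show that $u_n$ is of Cayley type. By Proposition \ref{prop:extension}, all such maps are $B$-Lipschitz with $B=B(M)$.

Suppose first that $\mm$ has a continuous periodic density $v:\R\to\Omega$. For $\tau\in[0,1]$ solve
\[
n_\tau^{-1}\dot n_\tau=(1-\tau)\hat e+\tau v,\qquad n_\tau(0)=n(0).
\]
These curves are monotone, because $U^{\ge0}$ is a closed semigroup. They lie in $\cQ_M$, because the doubling condition is convex. Since $v$ has compact image in $\Omega$, we have $\mm_{\tau'}\le(1+c|\tau-\tau'|)\mm_\tau$ on all intervals, for all $\tau,\tau'$. This inequality is preserved by recentering at any point of $\HH$. On the compact set of normalized curves, $u_n$ is a uniformly continuous function of $\mm$. So $u_{n_{\tau'}}$ is $\eps$-close to $G^\R\cdot u_{n_\tau}$ whenever $|\tau-\tau'|$ is small enough. The map at $\tau=0$ is Fuchsian. Finitely many applications of Proposition \ref{prop:open} show that $u_n=u_{n_1}$ is of Cayley type.

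In general, restrict $\mm$ to $[-j,j]$ and extend it to $\R$ by repeated reflection in the endpoints. The result is periodic, and it is doubling with a constant $M'=M'(M)$. Indeed, an interval of length at most $2j$ folds onto an interval of at least half its length, covering it at most twice, so \eqref{eq:holder} applies. A longer interval $I$ has measure comparable to $(|I|/j)\,\mm[-j,j]$. Now convolve with a smooth probability density supported in $[-1/j,1/j]$. This preserves the doubling constant. We obtain curves $n_j\in\cQ_{M'}$ with continuous periodic densities, with $n_j(0)=n(0)$ and $\mm_j\to\mm$. Hence $n_j\to n$ and $u_{n_j}\to u_n$. By Proposition \ref{prop:open}, $u_n$ is of Cayley type.

\begin{proof}[Proof of Theorem \ref{thm:positive}]
The equivalence was proved in \S\ref{sec:forward} and \S\ref{sec:backward}. By Proposition \ref{prop:extension}, a positive harmonic map is determined by its boundary map. So it is $\rho$-equivariant exactly when its boundary map is. The bijection now follows from Theorem \ref{thm:cayley} and the description of the image of $\Psi_e$ in its proof.

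By Proposition \ref{prop:tame}, $\sup|\phi|_k$ and the Lipschitz constant of $u$ bound each other. By Propositions \ref{prop:extension} and \ref{prop:apriori}, so do the Lipschitz constant and the quasisymmetry constant. Finally, $u$ is an equivariant quasi-isometric embedding, so $\Gamma$ acts properly on $Y$ through $\rho$. Since $\Gamma$ is torsion-free, $\rho$ is discrete and faithful.
\end{proof}

\begin{remark}
If $X$ is closed, then $\Gamma$ acts cocompactly on triples of distinct points of $\partial\HH$, so every equivariant positive circle is quasisymmetric. A representation with an equivariant regular map is $\Theta$-Anosov, with the same boundary map \cite{KLP1}. Hence the pairs in Theorem \ref{thm:positive} are precisely the $\Theta$-positive Anosov representations of \cite[\S8.2]{BCGGO}, with their boundary curves.
\end{remark}

\end{document}
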